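\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{remk}[theo]{Remark}
\newtheorem{ques}[theo]{Question}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
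\newcommand{\K}{\mathds{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sVec}{\mathrm{sVec}}
\newcommand{\vvec}{\mathrm{Vec}}
\newcommand{\Kar}{\mathrm{Kar}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\renewcommand{\H}{\mathrm{H}}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tors}{Tors}

\begin{document}
\title{On relative Witt groups and four-dimensional bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\E=\Rep(\widetilde G,z)$ be an arbitrary symmetric fusion category. We compute the Witt group $\W(\E)$ in terms of $\W=\W(\vvec)$ and the bordism group of $4$-manifolds with structure group $(\Spin\times\widetilde G)/\langle(-1,z)\rangle$. For $z=1$ this is a theorem of Johnson-Freyd, Ostrik and Yu. It follows that the minimal extension conjecture holds over $\E$ exactly when this bordism group is torsion-free, and that the order of the kernel of $\W\to\W(\E)$ is the least positive signature of such a manifold.
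\end{abstract}

\section{Introduction}

We work over an algebraically closed field $\K$ of characteristic zero. Fix a symmetric fusion category $\E$. Up to Witt equivalence, the braided fusion categories with M\"uger center $\E$ form an abelian group $\W(\E)$, see \cite{DNO}. The basic cases are the Witt group $\W=\W(\vvec)$ of \cite{DMNO} and the super Witt group $s\W=\W(\sVec)$. There is a homomorphism $S_\E:\W\to\W(\E)$, $[\D]\mapsto[\D\boxtimes\E]$.

By Deligne's theorem \cite{De} we have $\E\simeq\Rep(\widetilde G,z)$, where $\widetilde G$ is a finite group and $z$ is a central element with $z^2=1$. Put $G=\widetilde G/\langle z\rangle$. In the Tannakian case $z=1$, Johnson-Freyd, Ostrik and Yu \cite[Theorem 1.1]{JOY} proved that
\begin{equation}\label{JOYthm}
\W(\E)\cong\W\oplus\H^4(G,\K^\times),
\end{equation}
with $S_\E$ the inclusion of the first summand. In the super-Tannakian case $z\ne1$, de-equivariantization gives a surjection $\varphi_\E:\W(\E)\to s\W$, and \cite[Questions 6.1 and 6.3]{JOY} ask about the kernels of $S_\E$ and $\varphi_\E$.

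In this paper we determine $\W(\E)$ for every $\E$. Let $\Omega(\E)$ be the bordism group of closed smooth $4$-manifolds with a $(\Spin\times\widetilde G)/\langle(-1,z)\rangle$-structure. For $z=1$ these are oriented manifolds $M$ with a map $f:M\to BG$. For $z\neq1$ they carry in addition an identification of $w_2(M)$ with $f^*\kappa$, where $\kappa\in\H^2(G,\Z/2)$ classifies $\widetilde G\to G$. The group $\Omega(\E)$ is finitely generated of rank one. We write $\sigma:\Omega(\E)\to\Z$ for the signature, and $K3\in\Omega(\E)$ for the class of the K3 surface with constant $f$. We also fix an Ising braided category $\I$. Our main result, proved in Section \ref{structure}, is the following.

\begin{theo}\label{main}
There are a primitive $16$th root of unity $\zeta\in\K$ and a decomposition $\W=\W_0\oplus\Z/32$ such that the following holds for every symmetric fusion category $\E=\Rep(\widetilde G,z)$.
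\begin{enumerate}
\item[(i)] There is an exact sequence
\[
0\to\Z/16\to\W\oplus\Hom\big(\Omega(\E)/\langle K3\rangle,\K^\times\big)\to\W(\E)\to0 .
\]
The first map is $1\mapsto([\I],\zeta^{-\sigma})$. The second map restricts to $S_\E$ on $\W$, and if $z\ne1$ it sends the other summand isomorphically onto $\Ker(\varphi_\E)$.
\item[(ii)] $\W(\E)\cong\W_0\oplus\Hom\big(\Omega(\E)/\langle 2K3\rangle,\K^\times\big)$.
\end{enumerate}
\end{theo}

For $z=1$ we have $\Omega(\E)=\Z\oplus\H_4(G,\Z)$, and (i) reduces to \eqref{JOYthm}. The new case is $z\ne1$.

\begin{remk}
An answer in terms of twisted supercohomology was sketched by Johnson-Freyd and Reutter \cite[\S4.4]{JR}; as noted in \cite[\S3]{JF}, that sketch is not a complete proof. The classification of fusion $2$-categories \cite{DHJ} attaches to a group action on a slightly degenerate category an anomaly in a torsor over twisted supercohomology. Our invariant $\theta_\E$ is a group-valued version of this idea, although we do not use \cite{DHJ}. The comparison of categorical and topological twisted supercohomology is due to Debray, Ye and Yu \cite[Appendix A]{DYY}. We give a short proof of the form we need, which also locates the Ising class.
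\end{remk}

The proof has three steps. We first identify $\Ker(\varphi_\E)$ with a twisted supercohomology group. We then pass to bordism and show that $S_\E[\I]$ becomes $\zeta^\sigma$. Finally we use this class to solve the extension problem.

A \emph{minimal extension} of a braided fusion category $\C$ is an embedding into a non-degenerate braided fusion category in which the centralizer of $\C$ is its M\"uger center. M\"uger's \emph{minimal extension conjecture} \cite{Mu} asserts that one exists. It is false in general and true over $\sVec$ \cite{JR}. Over a super-Tannakian category there is a sequence of obstructions, each depending on earlier choices \cite{GV,JF}. Theorem \ref{main} gives a single complete obstruction and shows that all of its values occur.

\begin{coro}\label{corA}
Let $\E$ be any symmetric fusion category.
\begin{enumerate}
\item[(i)] $\Coker(S_\E)\cong\Hom(\Tors\Omega(\E),\K^\times)$. The minimal extension conjecture holds for all braided fusion categories with M\"uger center $\E$ if and only if $\Omega(\E)$ is torsion-free.
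\item[(ii)] If $\C$ has M\"uger center $\E$, then its $|G|$-th power with respect to $\boxtimes_\E$ has a minimal extension.
\end{enumerate}
\end{coro}

We also answer the two questions mentioned above, and prove the converse of \cite[Proposition 6.2]{JOY}.

\begin{coro}\label{corB}
Assume $z\neq1$, and write $\sigma(\Omega(\E))=d\Z$ with $d>0$.
\begin{enumerate}
\item[(i)] $\Ker(S_\E)$ is cyclic of order $d$. Each of $d=1,2,4,8,16$ occurs.
\item[(ii)] $\Ker(\varphi_\E)$ is finite. Its odd part is that of $\H^4(G,\K^\times)$, so it need not be $2$-primary.
\item[(iii)] $\varphi_\E$ splits if and only if $\E\simeq\sVec\boxtimes\Rep(G)$.
\end{enumerate}
\end{coro}

\begin{remk}
The subgroup $\Ker(S_\E)\subset\Z/16$ records the central charges of the minimal extensions of $\E$. It was computed in examples by Nikshych \cite{Ni}, and studied from the physical point of view in \cite{BCHM,TY}. In \cite[Theorems A and B]{TY} the indices $1,2,4$ appear; by Corollary \ref{corB} the indices $8$ and $16$ occur as well. The topological invariant $d$ goes back to Teichner \cite{Te}.
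\end{remk}

Section \ref{prelim} collects the results that we quote. We construct $\theta_\E$ in Section \ref{hom} and prove that it is bijective in Section \ref{iso}. Section \ref{bordism} deals with bordism and the Ising class, and Section \ref{structure} contains the proofs of the statements above.

\section{Preliminaries}\label{prelim}

\subsection{Witt groups}

We follow the terminology of \cite{DGNO,EGNO} and write Witt groups additively. A \emph{fusion category over $\E$} is a fusion category $\A$ with a braided functor $\E\to\cZ(\A)$ whose composite to $\A$ is fully faithful. For $\E=\sVec$ the last condition is automatic. The centralizer of $\E$ in $\cZ(\A)$ is denoted by $\cZ(\A,\E)$. A braided fusion category is \emph{non-degenerate over $\E$} if its M\"uger center is identified with $\E$; for $\E=\sVec$ it is called \emph{slightly degenerate}. The group $\W(\E)$ is the quotient of the monoid of such categories under $\boxtimes_\E$ by the submonoid of all $\cZ(\A,\E)$. We use the following facts.

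\begin{enumerate}
\item[(W1)] The map $S=S_{\sVec}:\W\to s\W$ is onto \cite{JR}. Its kernel is cyclic of order $16$, generated by $[\I]$ \cite[Proposition 5.14]{DNO}.
\item[(W2)] The group $s\W$ is the direct sum of its pointed part, an elementary abelian $2$-group and a free abelian group \cite[Proposition 5.18]{DNO}. The pointed part is the image of the pointed part of $\W$, which has exponent $8$. There is $\rho\in\W$ with $2\rho=[\I]$ \cite{NRWZ}.
\item[(W3)] The minimal extensions of a slightly degenerate category $\B$ form a torsor over the sixteen minimal extensions of $\sVec$, compatibly with Witt classes. The latter represent the sixteen elements of $\Ker(S)$, the generators being the Ising categories. Hence Witt equivalent minimal extensions of $\B$ are equivalent compatibly with the embeddings of $\B$. See \cite{LKW}, and \cite[\S3]{JF} for the statement without unitarity.
\item[(W4)] A braided tensor functor from a slightly degenerate category to a braided fusion category is fully faithful \cite[Corollary 3.26]{DMNO}. A non-degenerate category with trivial Witt class is a Drinfeld center \cite[Proposition 5.8]{DMNO}.
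\end{enumerate}

The next lemma is \cite[Theorem 3.2]{OY} and \cite[Proposition 4.1]{JR}. We recall the argument in order to keep track of the Witt class of the extension.

\begin{lemm}\label{OY}
Let $\C$ be non-degenerate over $\E$ and let $w\in\W$. Then $[\C]=S_\E(w)$ if and only if $\C$ has a minimal extension of class $w$.
\end{lemm}

\begin{proof}
If $\M$ is a minimal extension, then $\cZ(\M,\E)\simeq\C\boxtimes\M^{\rm rev}$, so $[\C]=S_\E[\M]$.

Conversely, suppose that $\C\boxtimes_\E\cZ(\A_1,\E)\simeq\D\boxtimes\cZ(\A_2,\E)$ with $[\D]=w$. This category has the minimal extension $\M=\D\boxtimes\cZ(\A_2)$. The forgetful functor $\cZ(\A_1,\E)\to\A_1$ is surjective \cite[Theorem 3.12]{DNO}. Its right adjoint sends $\mathbf 1$ to a connected \'etale algebra $\Lambda$ of dimension $\FPdim(\A_1)/\FPdim(\E)$, whose only simple summand in $\E$ is $\mathbf 1$. Now $\C$ centralizes $\cZ(\A_1,\E)$ and meets it in $\E$. So $X\mapsto X\otimes\Lambda$ embeds $\C$ in the category $\M^0_\Lambda$ of local modules. This category is non-degenerate of class $w$, and its dimension is $\FPdim(\M)/\FPdim(\Lambda)^2=\FPdim(\C)\FPdim(\E)$. Hence it is a minimal extension.
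\end{proof}

\begin{remk}
We use Lemma \ref{OY} in place of \cite[Theorem 3.5]{JOY}, because $[\C]=0$ does not in general imply $\C\simeq\cZ(\A,\E)$ with $\E\to\A$ fully faithful. For instance, the centralizer of $\E=\Rep(\Z/2)$ in $\cZ(\I)$ is Witt trivial by the lemma, but its only connected \'etale algebra of dimension $2$ lies in $\E$. This does not affect \eqref{JOYthm}: its proof only needs a minimal extension that is a Drinfeld center.
\end{remk}

Let $\cK$ be the $2$-groupoid of symmetric fusion categories equivalent to $\sVec$. It is a $K(\Z/2,2)$, with $\pi_2$ generated by the parity automorphism. Suppose $z\ne1$. De-equivariantization by $\Rep(G)\subset\E$ gives $\E_G\simeq\sVec$ with a $G$-action, that is, a map $\kappa:BG\to\cK$. Its class is that of the extension $\widetilde G\to G$.

For any space $X$ with a map $\kappa:X\to\cK$, $x\mapsto\R_x$, a \emph{family over $(X,\kappa)$} is a lift of $\kappa$ to the $2$-groupoid of pairs $(\R,\B)$ with $\B$ non-degenerate over $\R$. A family over $(BG,\kappa)$ is thus a slightly degenerate category with a $G$-action extending the action on $\E_G$. By \cite[\S4]{DGNO}, the constructions $\C\mapsto\C_G$ and $\B\mapsto\B^G$ identify these families with non-degenerate categories over $\E$. They take $\boxtimes_\E$ to $\boxtimes_{\sVec}$ and back. By definition $\varphi_\E[\C]=[\C_G]$, so $\varphi_\E S_\E=S$.

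\subsection{Module categories}

Let $\bS$ be a cocomplete symmetric monoidal $\infty$-category whose tensor product preserves colimits in each variable. Write $\Lin(\bS)$ for the $\infty$-category of cocomplete $\bS$-module categories and colimit-preserving module functors. In a larger universe it satisfies the same hypotheses, and its unit is $\bS$. For an algebra $A$ in $\bS$ let $\Mod_A$ denote right modules. We need the following results from \cite[\S\S4.8.4--4.8.5]{HA}.

\begin{enumerate}
\item[(M1)] The functor $\Alg(\bS)\to\Lin(\bS)$, $A\mapsto\Mod_A$, is symmetric monoidal.
\item[(M2)] The functor $A\mapsto(\Mod_A,A)$ to module categories with a chosen object is fully faithful. This holds also when $\bS$ is only monoidal.
\item[(M3)] Morphisms $\Mod_A\to\Mod_{A'}$ are the same as $A$-$A'$-bimodules. The product $\bM\otimes\Mod_A$ is the category of $A$-modules in $\bM$. The object $\Mod_A$ is dualizable, with dual the category of left modules.
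\end{enumerate}

We start from the $(2,1)$-category $\Kar$ of small additive idempotent complete $\K$-linear categories. For finite semisimple module categories over multifusion categories, the relative tensor product in $\Kar$ is the usual one \cite{ENO}. Indeed, the usual one is a category of bimodules over separable algebras, and each such bimodule is a summand of a free one.

We use the standard dictionary of \cite[\S3]{BJS}. A braided category $\B$ is an $E_2$-algebra, so $\Mod_\B$ is monoidal. An algebra in $\Mod_\B$ is a monoidal category $\A$ with a braided functor $\B\to\cZ(\A)$. A bimodule in $\Mod_\B$ is a bimodule category together with a monoidal isomorphism between the two resulting actions of $\B$ by bimodule endofunctors.

\section{Group homomorphism $\theta_\E:\Ker(\varphi_\E)\to\SH^4(BG,\kappa)$}\label{hom}

In Sections \ref{hom}--\ref{bordism} we assume $z\neq1$.

\subsection{Marked lines}

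For $\R\in\cK$ put
\[
\bS_1=\Mod_\R(\Kar),\qquad\bS_2=\Lin(\bS_1),\qquad\bS_3=\Lin(\bS_2).
\]
These depend functorially on $\R\in\cK$. The following description of the Picard spectrum of $\bS_1$ is well known.

\begin{lemm}\label{pic}
Invertible objects of $\bS_1$ are finite semisimple. The nonzero homotopy groups of $\Pic(\bS_1)$ are $\pi_0=\Z/2$, $\pi_1=\Z/2$ and $\pi_2=\K^\times$. Multiplication by the Hopf element $\eta$ is injective on $\pi_0$ and on $\pi_1$.
\end{lemm}

\begin{proof}
Objects of $\bS_1$ are enriched in super vector spaces, and enriched endomorphism algebras satisfy $\underline{\End}(m\boxtimes n)=\underline{\End}(m)\otimes\underline{\End}(n)$. Suppose $\M\boxtimes_\R\N\simeq\R$. For nonzero $m,n$ the left side is then a matrix superalgebra, so $\underline{\End}(m)$ is finite-dimensional and simple. Applying this to $m\oplus m'$ shows that $m$ generates $\M$. Thus $\M$ is the category of supermodules over $\K$ or over the Clifford algebra $\mathrm{Cl}_1$. Both are invertible.

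The group $\pi_1$ consists of the invertible objects $\mathbf 1,f$ of $\R$, and $\pi_2$ of the automorphisms of $\mathbf 1$. Multiplication by $\eta$ sends an invertible object to its self-symmetry. The flip of $\mathrm{Cl}_1\otimes\mathrm{Cl}_1$ negates $e_1e_2$, so it interchanges the two simple supermodules and represents $f$. The self-symmetry of $f$ is $-1$.
\end{proof}

\begin{defi}
A \emph{marked line} over $\R$ is an object $L\in\bS_3$ together with a homotopy class of equivalences $L\simeq\bS_2$.
\end{defi}

The space of marked lines is the universal cover of the unit component of $\Pic(\bS_3)$. With the tensor product, it is therefore the infinite loop space of the spectrum
\[
P_\R=\tau_{\ge2}\Pic(\bS_3)=\Sigma^2\Pic(\bS_1).
\]
These spectra form a local system $P$ on $\cK$. For $\kappa:X\to\cK$ the \emph{twisted supercohomology} group is
\[
\SH^4(X,\kappa)=\pi_0\Gamma(X,\kappa^*P),
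\]
the group of families of marked lines over $X$. The Postnikov tower of $P$ gives a filtration $\SH^4(X,\kappa)\supset F^3\supset F^4$. Here $F^3$ is the kernel of a natural homomorphism
\[
\lambda:\SH^4(X,\kappa)\to\H^2(X,\Z/2),
\]
the group $F^3/F^4$ is a subquotient of $\H^3(X,\Z/2)$, and $F^4$ is a quotient of $\H^4(X,\K^\times)$.

\subsection{Trivializations}

Let $\B$ be non-degenerate over $\R$. It is an $E_2$-algebra in $\bS_1$, so we may apply (M1) twice and define
\[
\bB=\Mod_\B(\bS_1)\in\Alg(\bS_2),\qquad L(\B)=\Mod_\bB(\bS_2)\in\bS_3 .
\]
The functor $L$ is symmetric monoidal. By (M3), morphisms $L(\B)\to\bS_2$ are the same as left $\bB$-modules.

\begin{defi}
A \emph{trivialization} of $\B$ is a fusion category $\A$ together with a minimal extension $\B\subset\cZ(\A)$.
\end{defi}

Equivalently, $\A$ is a fusion category over $\R$ with $\B\simeq\cZ(\A,\R)$. By Lemma \ref{OY} and (W4), a trivialization exists exactly when $[\B]=0$ in $s\W$. A trivialization is an algebra in $\bB$, so $\bA=\Mod_\A$ is a left $\bB$-module. Let $t_\A=-\otimes_\bB\bA:L(\B)\to\bS_2$ be the corresponding morphism. Part (i) below is a form of the known relation between Witt equivalence and higher Morita equivalence, compare \cite{BJSS,DS}.

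\begin{prop}\label{morita}
Let $\A,\A'$ be trivializations of $\B$.
\begin{enumerate}
\item[(i)] The morphism $t_\A$ is an equivalence. It sends $\bB$ to $\bA$.
\item[(ii)] The equivalences $t_\A$ and $t_{\A'}$ are homotopic.
\item[(iii)] Every $\bB$-linear equivalence $\Mod_\A\to\Mod_{\A'}$ is given by a finite semisimple bimodule category.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By (M3), $\bA$ is dualizable in $\bS_2$, and $\End(\bA)=\bA\otimes\bA^\vee$ is the category of modules over the fusion category $\A^e=\A^{\rm op}\boxtimes_\R\A$. (Here op reverses the tensor product.) The action map $\bB\to\End(\bA)$ is $\M\mapsto\M\boxtimes_\B\A$. The $\A^e$-module endofunctors of $\A$ are the objects of $\cZ(\A)$ that centralize $\R$, so they form $\B$. Hence $\A$ is an invertible $\B$-$\A^e$-bimodule \cite[Proposition 4.2]{ENO}, and the action map is an equivalence. Thus $\bA\otimes\bA^\vee\simeq\bB$ as $\bB$-bimodules.

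It remains to show that the evaluation $\bA^\vee\otimes_\bB\bA\to\bS_1$ is an equivalence. By the triangle identity it becomes one after tensoring with $\bA$. So it suffices to show that tensoring with $\bA$ reflects equivalences.

Let $h:\bM\to\bM'$ be a morphism in $\bS_2$ that induces an equivalence on $\A$-modules. Considering free modules, we get
\[
\Map(m,m'\otimes\A)\simeq\Map(hm,hm'\otimes\A).
\]
The unit $\R$ is a direct summand of $\A$ in $\bS_1$, so $h$ is fully faithful. Every $n\in\bM'$ is a retract of the $\A$-module $n\otimes\A$, which lies in the image of $h$. Since $\bM$ is idempotent complete, $h$ is an equivalence.

(ii) By (W3) there is a braided equivalence $\cZ(\A)\simeq\cZ(\A')$ compatible with the embeddings of $\B$. By \cite[Theorem 1.1]{ENO} it is induced by an invertible finite semisimple $\A$-$\A'$-bimodule category $\M$, through the identification of both centers with the bimodule endofunctors of $\M$. The compatibility with $\B$ therefore makes $\M$ a bimodule in $\bB$. So $-\boxtimes_\A\M$ is a $\bB$-linear equivalence $\Mod_\A\to\Mod_{\A'}$.

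(iii) Any other such equivalence differs from this one by an automorphism of the $\bB$-module $\Mod_{\A'}$. By (i), this automorphism is tensoring with an invertible object of $\bS_1$. Now apply Lemma \ref{pic}.
\end{proof}

Thus $L(\B)$ has a canonical marking whenever $[\B]=0$. Equivalences of pairs $(\R,\B)$ carry trivializations to trivializations, so they preserve the marking. A family $(\B_x)$ of Witt trivial categories over $(X,\kappa)$ therefore defines a class
\[
\theta(\B_x)_{x\in X}:=[x\mapsto L(\B_x)]\in\SH^4(X,\kappa),
\]
which is compatible with pullback. By construction:
\begin{itemize}
\item[$(*)$] This class vanishes if and only if there is a family of left $\bB_x$-modules $\bA_x$, each equivalent to $\Mod_\A$ for a trivialization $\A$ of $\B_x$.
\end{itemize}

\begin{prop}
The rule $[\C]\mapsto\theta(\C_G)$ defines a homomorphism $\theta_\E:\Ker(\varphi_\E)\to\SH^4(BG,\kappa)$.
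\end{prop}

\begin{proof}
By (W4), a braided functor $\B\to\cZ(\A)$ is a trivialization as soon as $\FPdim(\A)^2=2\FPdim(\B)$. So if $\A_i$ trivializes $\B_i$ for $i=1,2$, then $\A_1\boxtimes_\R\A_2$ trivializes $\B_1\boxtimes_\R\B_2$. By (M1) the associated equivalence is $t_{\A_1}\otimes t_{\A_2}$. Hence $\theta$ is additive.

Now let $\C=\cZ(\F,\E)$ for a fusion category $\F$ over $\E$. Then $\F_G$ is a fusion category with a $G$-action, and there is an equivariant braided functor $\C_G\to\cZ(\F_G)$. It is a trivialization because
\[
2\FPdim(\C_G)=\FPdim(\F)^2/|G|^2=\FPdim(\F_G)^2 .
\]
So $\theta(\C_G)=0$ by $(*)$, and $\theta$ descends to Witt classes.
\end{proof}

\section{Isomorphism $\Ker(\varphi_\E)\simeq\SH^4(BG,\kappa)$}\label{iso}

\begin{lemm}\label{inj}
The homomorphism $\theta_\E$ is injective.
\end{lemm}

\begin{proof}
Let $\B=\C_G$ and suppose $\theta(\B)=0$. We will find a minimal extension of $\C$ that is a Drinfeld center. Lemma \ref{OY} then gives $[\C]=0$.

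By $(*)$ there are a trivialization $\A$ of $\B$ and an action of $G$ on $\bA=\Mod_\A$ compatible with its action on $\bB$. An element $g$ acts by a $\bB$-linear equivalence $\Mod_{\A^g}\to\Mod_\A$, where $\A^g$ is $\A$ with the embedding of $\B$ twisted by $g$. By Proposition \ref{morita}(iii), the image $g(\A)$ of the regular module is a finite semisimple indecomposable $\A$-module category. The induced object
\[
\M=\bigoplus_{g\in G}g(\A)\in\bA
\]
is a homotopy fixed point of $G$.

Let $\T$ be the multifusion category of $\A$-module endofunctors of $\M$. The bimodule $\M$ is invertible, and it identifies $\cZ(\T)$ with $\cZ(\A)\supset\B$. So $\T$ is an algebra in $\bB$, and $(\Mod_\T,\T)\simeq(\bA,\M)$ as $\bB$-modules with a chosen object. By (M2), the action of $G$ on $(\bA,\M)$ comes from an action on the monoidal category $\T$ for which $\B\to\cZ(\T)$ is equivariant.

The simple summands $\mathbf 1_g$ of the unit of $\T$ are the projections onto the $g(\A)$. The group $G$ permutes them freely and transitively. Hence $\F=\T^G$ has a simple unit, so it is a fusion category. Moreover $Y\mapsto\mathbf 1_e\otimes Y$ is an equivalence
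\[
\F\simeq\bigoplus_{g\in G}\mathbf 1_e\otimes\T\otimes\mathbf 1_g .
\]
This is a faithful $G$-grading of $\F$ with trivial component $\A$. So $\FPdim(\F)=|G|\FPdim(\A)$.

The equivariant embedding $\B\to\cZ(\T)$ gives braided functors
\[
\C=\B^G\to\cZ(\T)^G\to\cZ(\F).
\]
The first is fully faithful. For the second, note that every $Y\in\T$ is a summand of the equivariant object $\bigoplus_gg(Y)$. So a morphism that commutes with the half-braidings against equivariant objects commutes with all half-braidings. Hence the second functor is fully faithful too. Finally,
\[
\FPdim\cZ(\F)=2|G|^2\FPdim(\B)=\FPdim(\C)\FPdim(\E).
\]
Thus the centralizer of $\C$ in $\cZ(\F)$, which contains $\E$, equals $\E$.
\end{proof}

For surjectivity we kill the given class on a finite extension of $G$. This idea comes from \cite{WWW}, and it is used for Tannakian categories in \cite{JR,JOY}.

\begin{prop}\label{surj}
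The homomorphism $\theta_\E$ is surjective.
\end{prop}

\begin{proof}
Let $\alpha\in\SH^4(BG,\kappa)$ be the class of a family of marked lines $L_x$.

A cohomology class of a finite group, of degree at least $2$ and with finite coefficients, vanishes after pullback along some surjection of finite groups. Indeed, it vanishes on a free profinite group mapping onto the given group, hence on a finite quotient. The same is true with coefficients $\K^\times$, since every such class comes from a finite group of roots of unity. Applying this in turn to the three Postnikov layers of $P$, we find a surjection of finite groups $p:H\to G$ with $p^*\alpha=0$. Let $N$ be its kernel.

Choose a family of equivalences $\bS_2\simeq L_{p(y)}$, $y\in BH$, in the marked class. Let $\ell_y\in L_{p(y)}$ be the image of the unit $\bS_1$. Taking the limit over the homotopy fiber of $BH\to BG$ gives a family of objects
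\[
\bA_x=\lim_{y\in p^{-1}(x)}\ell_y\ \in L_x .
\]

Fix $x$ and a point of $p^{-1}(x)\simeq BN$, and use this point to identify $L_x$ with $\bS_2$. The diagram $y\mapsto\ell_y$ becomes a pointed map $BN\to B\Pic(\bS_1)$, that is, a coherent homomorphism $n\mapsto\A_n$ to invertible $\R$-module categories. These are finite semisimple by Lemma \ref{pic}. By \cite[Theorem 7.7]{ENO}, the associated algebra $\A=\bigoplus_{n\in N}\A_n$ in $\bS_1$ is a fusion category, an $N$-graded extension of $\R$. Limits in $\bS_2$ are computed on underlying categories. So an object of $\bA_x$ is an object $\M\in\bS_1$ with coherently associative equivalences $\M\boxtimes_\R\A_n\simeq\M$, which is the same as an $\A$-module. Thus $\bA_x\simeq\Mod_\A$.

Put $\B=\cZ(\A,\R)$. Proposition \ref{morita}(i) gives an equivalence
\[
t_\A:(L(\B),\bB)\simeq(L_x,\bA_x),
\]
and it respects the markings.

The functor $\B\mapsto(L(\B),\bB)$ on $E_2$-algebras in $\bS_1$ is fully faithful. Indeed, $\Alg(\Alg(\bS_1))\to\Alg(\bS_2)$ is fully faithful by (M1) and (M2) for $\bS_1$, and we compose it with the functor of (M2) for $\bS_2$. Each member of the family $(L_x,\bA_x)$ lies in the essential image. So the whole family comes from a family $(\B_x)$ over $(BG,\kappa)$ with fiber $\B$, and the class of this family is $\alpha$. The category $\C=\B^G$ then satisfies $\theta_\E[\C]=\alpha$.
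\end{proof}

Together these give:

\begin{theo}\label{thetaiso}
The map $\theta_\E:\Ker(\varphi_\E)\to\SH^4(BG,\kappa)$ is an isomorphism. \qed
\end{theo}

\section{The Ising class and the signature}\label{bordism}

The categories $\I\boxtimes\R$, $\R\in\cK$, form a Witt trivial family over $(\cK,\mathrm{id})$. Let $u\in\SH^4(\cK,\mathrm{id})$ be its class. Since $(\I\boxtimes\E)_G=\I\boxtimes\E_G$, we have
\begin{equation}\label{universal}
\theta_\E(S_\E[\I])=\kappa^*u .
\end{equation}
Recall that $\H^2(\cK,\Z/2)$ and $\H^3(\cK,\Z/2)$ are generated by the fundamental class $\iota$ and by $\Sq^1\iota$.

\begin{lemm}\label{lead}
We have $\lambda(u)=\iota$.
\end{lemm}

\begin{proof}
Otherwise $u$ lifts to $\tau_{\ge3}P$, and the image of the lift in $\H^3(\cK,\Z/2)$ is a multiple of $\Sq^1\iota$. Take $\widetilde G=\Z/4$, so that $G=\Z/2$ and $\kappa\neq0$. Then $\Sq^1\kappa=0$ and $\H^4(G,\K^\times)=0$, so $\kappa^*u=0$. By \eqref{universal} and Lemmas \ref{inj} and \ref{OY}, $\E$ has a minimal extension $\M$ of class $[\I]$.

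This is impossible, by the following argument (compare \cite{GV}). De-equivariantize the centralizer of $\Rep(G)$ in $\M$. The result is a minimal extension of $\E_G$ of class $[\I]$, hence an Ising category, with a $G$-action extending that on $\E_G$. Every tensor autoequivalence of an Ising category is isomorphic to the identity. Every tensor automorphism of the identity is trivial on the fermion, which lies in the adjoint subcategory. So the action on $\E_G$ is trivial, contradicting $\kappa\ne0$.
\end{proof}

Let $w:B\SO\to\cK$ represent $w_2$. For $\kappa:X\to\cK$ let $\Omega_*(X,\kappa)$ be the bordism groups defined by $X\times_\cK B\SO\to B\SO$. Thus $\Omega_4(BG,\kappa)=\Omega(\E)$, $\Omega_*(\cK,\mathrm{id})=\Omega_*^{\SO}$, and a point gives $\Omega^{\Spin}_*$. The groups $\Omega_n^{\Spin}$ agree with the stable stems for $n\le2$, while $\Omega_3^{\Spin}=0$ and $\Omega_4^{\Spin}=\Z\cdot K3$ with $\sigma(K3)=-16$. The first assertion below is a bordism form of the comparison in \cite[Appendix A]{DYY}.

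\begin{prop}\label{compare}
For connected $X$ there is an isomorphism, natural in $(X,\kappa)$,
\[
\SH^4(X,\kappa)\cong\Hom\big(\Omega_4(X,\kappa)/\langle K3\rangle,\K^\times\big).
\]
It sends $\kappa^*u$ to $\zeta^\sigma$, where $\zeta$ is a primitive $16$th root of unity independent of $X$.
\end{prop}

\begin{proof}
Since $\K^\times$ is divisible, there is a spectrum $J$ with $[Y,J]=\Hom(\pi_4Y,\K^\times)$ for all spectra $Y$. Let $V$ be the local system of sphere spectra on $B\SO$ whose colimit is $M\SO$. Consider the local systems of function spectra
\[
Q=F(w^*P\wedge V,J),\qquad Q'=F(V,J)
\]
on $B\SO$, with the evaluation pairing $Q\wedge w^*P\to Q'$. The nonzero homotopy groups of $Q$ are $\pi_0=\End(\K^\times)$ and $\pi_1=\pi_2=\Z/2$. Let $e\in\pi_0Q$ be the identity of $\K^\times$. By the statement about $\eta$ in Lemma \ref{pic}:
\begin{itemize}
\item pairing with $e$ gives isomorphisms $\pi_qP\to\pi_qQ'$ for $q=2,3,4$;
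\item the pairings $\pi_1Q\otimes\pi_2P\to\pi_3Q'=\Z/2$ and $\pi_2Q\otimes\pi_2P\to\pi_4Q'=\K^\times$ are nonzero.
\end{itemize}

We claim that $e$ extends to a section of $Q$. In the Atiyah--Hirzebruch spectral sequence of $Q$ the only obstructions are
\[
d_2e\in\H^2(B\SO,\Z/2)=\{0,w_2\},\qquad d_3e\in\H^3(B\SO,\Z/2)=\{0,w_3\}.
\]
By Lemma \ref{lead}, the class $w_2\in\H^2(B\SO,\pi_2P)$ detects $w^*u$, so it is a permanent cycle. The Leibniz rule gives $d_r(e\cdot w_2)=d_r(e)\cdot w_2$ in the spectral sequence of $Q'$. By the Thom isomorphism, the latter is the spectral sequence for $J^*(M\SO)$. Let $U$ be the Thom class.

The class $d_2(e\cdot w_2)$ corresponds to $\Sq^2(w_2U)=w_2^2U+w_2^2U=0$. Since $w_2^2\ne0$, we get $d_2e=0$. If $d_3e=w_3$, then $(-1)^{w_2w_3U}\in\H^5(M\SO,\K^\times)$ is a boundary. It is then killed by the edge map to $\Hom(\Omega_5^{\SO},\K^\times)$, which is evaluation on manifolds. But $w_2w_3$ is nonzero on $\SU(3)/\SO(3)$. So $d_3e=0$, and the claim follows.

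Fix such a section. By adjunction it is a map $P\to F(w_!V,J)$ of local systems on $\cK$, where the fiberwise colimit $w_!V$ has fiber $M\Spin$. The homotopy groups of the target are $\pi_q=\Hom(\Omega^{\Spin}_{4-q},\K^\times)$. By the first property of $e$ above, and since $\Omega_3^{\Spin}=0$, the map identifies $P$ with $\tau_{\ge1}F(w_!V,J)$. Taking sections over $X$ gives an exact sequence
\[
0\to\SH^4(X,\kappa)\to\Hom(\Omega_4(X,\kappa),\K^\times)\to\Hom(\Omega_4^{\Spin},\K^\times),
\]
which is the first assertion.

For $X=\cK$ the signature identifies $\Omega_4^{\SO}/\langle K3\rangle$ with $\Z/16$. So $u=\zeta^\sigma$ with $\zeta^{16}=1$. Since $\lambda(u)\neq0$, the class $u$ is not divisible by $2$, and $\zeta$ is primitive. The general case follows by naturality.
\end{proof}

The proof also identifies the differentials $d_2$ in the spectral sequence for $\SH^*(X,\kappa)$. They are given by $\Sq^2$ on a Thom spectrum with $\Sq^1U=0$ and $\Sq^2U=\kappa U$. On the rows $\pi_2P$ and $\pi_3P$ they are therefore
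\begin{equation}\label{d2}
a\mapsto\Sq^2a+\kappa a\qquad\text{and}\qquad b\mapsto(-1)^{\Sq^2b+\kappa b}.
\end{equation}

\section{Structure of $\W(\E)$ and minimal extensions}\label{structure}

Write $\widehat\Omega=\Hom(\Omega(\E)/\langle K3\rangle,\K^\times)$ additively, and put $s=\zeta^\sigma\in\widehat\Omega$. The group $\widehat\Omega$ is finite.

\begin{proof}[Proof of Theorem \ref{main}]
(i) If $z=1$, then $\widehat\Omega=\langle s\rangle\oplus\H^4(G,\K^\times)$ with $s$ of order $16$. The sequence follows from \eqref{JOYthm} by sending $s$ to $S_\E[\I]$.

Let $z\ne1$. Theorem \ref{thetaiso} and Proposition \ref{compare} give an isomorphism $j:\widehat\Omega\to\Ker(\varphi_\E)$, and $j(s)=S_\E[\I]$ by \eqref{universal}. Since $\varphi_\E S_\E=S$ is onto, so is $S_\E+j$. Suppose $S_\E(v)+j(\chi)=0$. Applying $\varphi_\E$ and (W1) gives $v=n[\I]$ for some $n$, and then $\chi=-ns$. So the kernel is generated by $([\I],-s)$, which has order $16$.

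(ii) By (W1) and (W2), the torsion subgroup of $\W$ is killed by $32$, and the quotient by it is free. The element $\rho$ has order $32$, and $\Z/32$ is injective as a module over itself. Hence $\W=\W_0\oplus\langle\rho\rangle$ for some subgroup $\W_0$. By (i),
\[
\W(\E)\cong\W_0\oplus\big(\langle\rho\rangle\oplus\widehat\Omega\big)/\langle(2\rho,-s)\rangle .
\]
The second summand has order $2|\widehat\Omega|$. Choose $\xi$ with $\xi^2=\zeta$. The character $\xi^\sigma$ takes the value $-1$ on $K3$. So it generates, together with the index two subgroup $\widehat\Omega$, the group $\Hom(\Omega(\E)/\langle2K3\rangle,\K^\times)$. Thus $\rho\mapsto\xi^\sigma$ defines a surjection from the second summand onto this group. The orders agree, so it is an isomorphism.
\end{proof}

Let $\sigma(\Omega(\E))=d\Z$; then $d$ divides $16$. The kernel of $\sigma$ is $\Tors\Omega(\E)$, so we have an exact sequence
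\[
0\to\Tors\Omega(\E)\to\Omega(\E)/\langle K3\rangle\to d\Z/16\Z\to0 .
\]
Passing to characters gives
\begin{equation}\label{dual}
|\langle s\rangle|=16/d,\qquad\widehat\Omega/\langle s\rangle\cong\Hom(\Tors\Omega(\E),\K^\times).
\end{equation}
For $z\ne1$ we identify $\widehat\Omega$ with $\SH^4(BG,\kappa)$. Then $\lambda(s)=\kappa$ by Lemma \ref{lead}.

\begin{proof}[Proof of Corollary \ref{corA}]
By Theorem \ref{main}(i) we have $\Coker(S_\E)\cong\widehat\Omega/\langle s\rangle$. So (i) follows from \eqref{dual} and Lemma \ref{OY}.

For (ii) we must show that $|G|$ kills $\widehat\Omega/\langle s\rangle$. Let $m$ be the exponent of $\H^4(G,\K^\times)$. This cohomology group vanishes for cyclic groups, so by transfer $m$ divides the index of every cyclic subgroup of $G$. If $z=1$ or $|G|$ is odd, then $m$ kills $\widehat\Omega/\langle s\rangle$ and we are done.

Now let $z\ne1$ and let $|G|$ be even. The filtration shows that $4m$ kills $\widehat\Omega$ and $2m$ kills $F^3$. If $G$ has an element of order $4$, then $4m$ divides $|G|$. Otherwise a Sylow $2$-subgroup of $G$ is elementary abelian, so $\H^*(G,\Z/2)$ is a subring of a polynomial ring. By \eqref{d2}, every $a$ in the image of $\lambda$ satisfies $a(a+\kappa)=0$, so $a\in\{0,\kappa\}$. Hence $\widehat\Omega=F^3+\langle s\rangle$. Since $G$ has an element of order $2$, the number $2m$ divides $|G|$.
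\end{proof}

\begin{exam}
Let $z\neq1$ and suppose that all Sylow subgroups of $G$ are cyclic. Then $\H^4(G,\K^\times)=0$, so $\widehat\Omega=0$ if $|G|$ is odd. If $|G|$ is even, the mod $2$ cohomology of $G$ is that of its Sylow $2$-subgroup, with basis $x,y,xy,y^2,xy^2$ in degrees $1,\dots,5$. For $\kappa=0$, both $y$ and $xy$ support nonzero differentials \eqref{d2}, so $\widehat\Omega=0$. For $\kappa=y$ we have $xy=d_2x$, so $\widehat\Omega=\langle s\rangle\cong\Z/2$. In all these cases the minimal extension conjecture holds over $\E$. The group $\W(\E)$ is $\W_0\oplus\Z/2$ if $\kappa=0$, and $\W_0\oplus\Z/4$ otherwise.
\end{exam}

To realize all values of $d$ we need a manifold of odd signature. The failure of Rokhlin's bound for manifolds with spin universal cover was studied in \cite{Te}; we include a construction for completeness.

\begin{lemm}\label{odd}
There is a finite subgroup $\widetilde G\subset\SU(8)$ containing $z=-1$ for which $d=1$.
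\end{lemm}

\begin{proof}
Let $\Gamma=\SU(8)/\{\pm1\}$, and let $\kappa\in\H^2(B\Gamma,\Z/2)$ be the obstruction to lifting to $\SU(8)$. Let $T$ be the diagonal torus of $\Gamma$ and $N$ its normalizer. We describe $T$-bundles by their rational Chern roots.

On $\mathbb{CP}^2$ take four roots $h/2$ and four roots $-h/2$, where $h$ is the hyperplane class. This bundle has $\kappa=w_2$ and $c_2=-1$. On $S^2\times S^2$ take the roots $a,-b,b-a,0,\dots,0$, where $a,b$ are the standard generators. This bundle has $\kappa=w_2=0$ and $c_2=1$. The disjoint union gives a class $\beta\in\Omega_4(BN,\kappa)$ of signature $1$. Since $\H^*(BN,\mathbb Q)=\mathbb Q[c_2,\dots,c_8]$, its image in $\H_4(BN,\mathbb Q)$ is zero.

Let $T_\infty$ be the torsion subgroup of $T$. As $T/T_\infty$ is uniquely divisible, the map $N/T_\infty\to N/T$ splits. The preimage of a splitting is a locally finite subgroup $N_\infty\subset N$, which we regard as discrete. The map $BT_\infty\to BT$ is an isomorphism on mod $p$ homology for every prime $p$, hence so is $BN_\infty\to BN$. Moreover $BN_\infty$ is rationally acyclic. Therefore
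\[
\H_*(BN,BN_\infty;\Z)=\widetilde\H_*(BN,\mathbb Q),
\]
which vanishes below degree $4$. It follows that the relative bordism group in degree $4$ is $\H_4(BN,\mathbb Q)$. So $\beta$ lifts to $\Omega_4(BN_\infty,\kappa)$, and thus to $\Omega_4(BG,\kappa)$ for some finite $G\subset N_\infty$. Take $\widetilde G$ to be the preimage of $G$ in $\SU(8)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
(i) By Theorem \ref{main}(i) we have $\Ker(S_\E)=\{n[\I]:ns=0\}$. This has order $d$ by \eqref{dual}.

For a subgroup $H\subset G$, let $d_H$ be the invariant of $(H,\kappa|_H)$. Pushing forward along $BH\to BG$ shows that $d_G$ divides $d_H$. Passing to finite covers shows that $d_H$ divides $[G:H]d_G$. So a Sylow $2$-subgroup of the group $G$ of Lemma \ref{odd} has $d=1$. Descend from it to the trivial group through subgroups of index $2$. At each step $d$ is unchanged or doubled, and at the end $d=16$. Hence all five values occur.

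(ii) The group $\Ker(\varphi_\E)\cong\widehat\Omega$ is finite. After inverting $2$, only $\pi_4P$ survives, so the odd part of $\widehat\Omega$ is that of $\H^4(G,\K^\times)$. It is nonzero for $G=(\Z/3)^2$.

(iii) The element $S(\rho)\in s\W$ has order $2$. If $\varphi_\E$ splits, this element has a lift of order $2$, which we can write as $S_\E(\rho)-j(\chi)$. Then $s=2\chi$, so $\kappa=\lambda(s)=0$. This means that $\E\simeq\sVec\boxtimes\Rep(G)$. Conversely, for such $\E$ the map $[\B]\mapsto[\B\boxtimes\Rep(G)]$ is a splitting \cite[Proposition 6.2]{JOY}.
\end{proof}

The character attached to a category was constructed by obstruction theory, which leaves the following open.

\begin{ques}
Let $\C$ be a ribbon fusion category with M\"uger center $\E$. Can the character of $\Tors\Omega(\E)$ assigned to $\C$ by Corollary \ref{corA} be computed by a state sum of Crane--Yetter type?
\end{ques}

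\end{document}
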